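\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand\C{\mathbb C}
\newcommand\F{\mathbb F}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\renewcommand\P{\mathbb P}
\renewcommand\O{\mathcal O}
\newcommand\Ql{\mathbb Q_\ell}
\newcommand\Qlb{\overline{\mathbb Q}_\ell}
\newcommand\kbar{{\bar k}}
\newcommand\cA{\mathcal A}
\newcommand\cE{\mathcal E}
\newcommand\et{\textrm{\'et}}
\newcommand\odd{\mathrm{odd}}
\newcommand\pt{\mathrm{pt}}
\DeclareMathOperator\alt{alt}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\td{td}
\DeclareMathOperator\CH{CH}
\DeclareMathOperator\id{id}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\Sym{Sym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
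\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Derived equivalent fourfolds]{Galois representations \\ of derived equivalent fourfolds \\ and their zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that derived equivalent smooth, projective fourfolds over an arbitrary field have isomorphic $\ell$-adic cohomology in each degree, as Galois representations. In particular, over a finite field they have the same zeta function. This is predicted by Orlov's conjecture on motives and was known up to dimension three. In any dimension $n$, we show that the sum of the cohomology groups of degree congruent to $n$ modulo $4$, suitably twisted, is a derived invariant.

Over $\C$, the analogous statement for Hodge numbers rests on the Hodge--Riemann relations. We prove a substitute that holds in every characteristic: if $\Gamma$ is an algebraic correspondence and $\Gamma^\dagger$ is its adjoint for the Hodge forms, then $\Gamma^\dagger\Gamma$ has no negative rational eigenvalue. The proof applies the hard Lefschetz theorem to projective bundles over high powers of the given varieties.
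\end{abstract}

\maketitle

\section{Introduction}

Given smooth, projective varieties $X$ and $Y$ over a field $k$, an equivalence $D(X)\cong D(Y)$ of their derived categories induces isomorphisms of Galois representations
\begin{equation}\label{mukai}
\bigoplus_p H^{2p}(X)(p)\cong\bigoplus_p H^{2p}(Y)(p),\qquad
\bigoplus_p H^{2p-1}(X)(p)\cong\bigoplus_p H^{2p-1}(Y)(p)
\end{equation}
on $\ell$-adic cohomology \cite[Lem.~3.1]{Hon15}. These isomorphisms mix the degrees. Orlov \cite{Orl05} has conjectured that $X$ and $Y$ nevertheless have isomorphic rational motives. If so, each $H^i$ is a derived invariant, and over a finite field so is the number of rational points.

The equality of zeta functions was proved for K3 surfaces by Lieblich and Olsson \cite{LO15}, and for abelian varieties, surfaces and threefolds by Honigs \cite{Hon15,Hon18}. The case of threefolds uses the derived invariance of $H^1$, due to Popa and Schnell \cite{PS11} over $\C$ and extended to all fields in the appendix to \cite{Hon18}. For fourfolds, the same method gives the groups of odd degree \cite[Rmk.~1.4]{ACMV}. In even degree it gives only the sum $H^2(1)^{\oplus2}\oplus H^4(2)$, which does not determine the number of points.

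Frei and Honigs \cite{FH} meet this difficulty in their study of symplectic fourfolds $K_A(v)$ of Kummer type. They find a permutation representation inside $H^4(K_A(v))(2)$ and use it to obstruct derived equivalences. To extract it from \eqref{mukai}, they assume that the underlying abelian surfaces are isogenous, so that $H^2$ may be cancelled.

In this paper, we separate $H^2$ from $H^4$ for all fourfolds:

\begin{thm}[Theorem~\ref{thm:four}]\label{thm:introfour}
Let $X$ and $Y$ be derived equivalent smooth, projective fourfolds over an arbitrary field $k$, and let $\ell$ be a prime invertible in $k$. Then for every $i$ there is a Galois equivariant isomorphism
\[H^i_{\et}(X_\kbar,\Ql)\cong H^i_{\et}(Y_\kbar,\Ql).\]
In particular, if $k$ is finite, then $X$ and $Y$ have the same zeta function.
\end{thm}

No liftability or semisimplicity is assumed. Over a number field, the theorem shows that $X$ and $Y$ have the same $L$-function in each degree. For fourfolds of Kummer type, it removes both the isogeny hypothesis and the restriction on the field from \cite[Prop.~5.5]{FH}; see Corollary~\ref{cor:kummer}.

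Theorem~\ref{thm:introfour} comes from a refinement of \eqref{mukai} that holds in every dimension:

\begin{thm}[Theorem~\ref{thm:modfour}]\label{thm:intromodfour}
Let $X$ be a smooth, projective variety of dimension $n$ over an arbitrary field. Then each of the Galois representations
\[\bigoplus_{j\text{ even}}H^{n+2j}(X)(j)\qquad\text{and}\qquad\bigoplus_{j\text{ odd}}H^{n+2j}(X)(j)\]
is a derived invariant.
\end{thm}

For instance, $H^{n-2}$ is a derived invariant when $n\le7$, and so is all the odd cohomology of a fivefold. We do not settle the invariance of zeta functions in dimension five or more.

\medskip

Over $\C$, the Hodge numbers of fourfolds were recently shown to be derived invariants. The argument, reported by Antieau \cite{Ant26}, combines work of Abuaf \cite{Abu17} with the observation that the signature is a derived invariant. Abuaf \cite{Abu26} then computed a signature on each Hochschild homology group, obtaining the analogue of Theorem~\ref{thm:intromodfour} for Hodge numbers. Section~\ref{sec:derived} is an $\ell$-adic version of this idea.

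The obstacle in positive characteristic is that $\ell$-adic cohomology has no signature. Grothendieck's standard conjecture of Hodge type \cite{Gro69} is meant to replace the Hodge--Riemann relations, but it is known only in special cases (see \cite{Anc21,OAI26,LP26}). Moreover, we need positivity for operators built from the inverse of the Lefschetz isomorphism, which we do not assume to be algebraic. We note also that Hodge numbers are not derived invariants in positive characteristic \cite{AB23}.

A polarization on $X$ determines an analogue of the Hodge star operator on the even cohomology of $X$, and hence a symmetric bilinear form, which we call the Hodge form (Definition~\ref{def:hodge}). Most of the paper is devoted to the following result.

\begin{thm}[Theorem~\ref{thm:pos}]\label{thm:intropos}
Let $X$ and $Y$ be polarized smooth, projective varieties over an algebraically closed field. Let $\Gamma$ be the map on even $\ell$-adic cohomology induced by a class in $\CH^*(X\times Y)_\Q$, and let $\Gamma^\dagger$ be its adjoint for the Hodge forms. Then $\Gamma^\dagger\Gamma$ has no negative rational eigenvalue.
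\end{thm}

The proof goes as follows. From a negative eigenvalue we produce a polarized variety $(W,L)$, a primitive class $\alpha$, and an algebraic class $z$ with $z\alpha=\mu L^j\alpha$, where $\mu$ is purely imaginary. On a suitable projective bundle over $W$, the class $\alpha$ then behaves like the fundamental class of a variety whose volume function takes complex values. On a high power of this bundle, the argument of the volume turns quickly as the polarization moves, and we can arrange that its average along a segment of ample classes is exactly zero. This contradicts the hard Lefschetz theorem on a further $\P^1$-bundle.

The use of hard Lefschetz on projective bundles to obtain nonvanishing results goes back to Bloch and Gieseker \cite{BG71}. The operators that we adjoin to algebraic correspondences in Section~\ref{sec:pos} are those of Kleiman \cite[\S1.4]{Kle68} and of Andr\'e's motivated cycles \cite{And96}.

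\subsubsection*{Outline}
In Section~\ref{sec:lef}, we recall the Lefschetz action of $\SL_2$ and define the Hodge form. In Section~\ref{sec:bundles}, we rule out imaginary eigenvalues for multiplication by an algebraic class. In Section~\ref{sec:pos}, we deduce Theorem~\ref{thm:intropos}, first over $\overline\F_p$ and then by specialization. In Section~\ref{sec:derived}, we prove Theorems~\ref{thm:introfour} and~\ref{thm:intromodfour} and return to fourfolds of Kummer type.

\subsubsection*{Notation}
Varieties are smooth, projective and geometrically connected. A polarization is an ample line bundle, which we identify with its first Chern class. We write $D(X)$ for the bounded derived category of coherent sheaves; equivalences are exact and $k$-linear. The bundle $\P(E)$ parametrizes rank one quotients of $E$.

We fix a prime $\ell$ invertible in $k$, write $H^i(X):=H^i_{\et}(X_\kbar,\Ql)$, and set
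\begin{gather*}
V^p(X):=H^{2p}(X)(p)\otimes\Qlb,\qquad V(X):=\textstyle\bigoplus_pV^p(X),\\
V^{\odd}(X):=\textstyle\bigoplus_pH^{2p-1}(X)(p)\otimes\Qlb.
\end{gather*}
The ring $V(X)$ is commutative. We write $\int$ for its trace map and $\pt$ for the class of a point. A class is \emph{algebraic} if it lies in the image of $\CH^*(X_\kbar)_\Q$; thus algebraic classes form a vector space over $\Q$.

\section{Lefschetz operators and the Hodge form}\label{sec:lef}

In this section and the next, $k$ is algebraically closed. Let $(X,L)$ be a polarized variety of dimension $n$. We say that a class in $H^i(X)$ has \emph{weight} $i-n$. (This is a weight for $\SL_2$; Frobenius weights play no role.) The hard Lefschetz theorem \cite[Thm.~4.1.1]{Del80} states that for $a\ge0$, multiplication by $L^a$ is an isomorphism from weight $-a$ to weight $a$.

For $s\ge0$, let $P_s=P_s(X)\subset V(X)$ be the space of classes of weight $-s$ killed by $L^{s+1}$. It is zero unless $s\le n$ and $s\equiv n\pmod2$. We have the Lefschetz decomposition
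\begin{equation}\label{lefdec}
V(X)=\bigoplus_s\bigoplus_{t=0}^sL^tP_s.
\end{equation}
There is a unique operator $\Lambda$ that forms an $\mathfrak{sl}_2$-triple with $L$ and the weight grading, and $P_s$ is the kernel of $\Lambda$ in weight $-s$. This makes $V(X)$, and in the same way $V^{\odd}(X)$, a representation of $\SL_2(\Qlb)$. The element $w:=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ acts as $\exp(L)\exp(-\Lambda)\exp(L)$, that is,
\begin{equation}\label{weyl}
w(L^tx)=(-1)^t\frac{t!}{(s-t)!}\,L^{s-t}x\qquad(x\in P_s).
\end{equation}
In particular, $w^2=(-1)^n$ on $V(X)$.

\begin{defn}\label{def:hodge}
Let $a\mapsto a^\vee$ be the ring automorphism of $V(X)$ that acts by $(-1)^p$ on $V^p(X)$. For $a,b\in V(X)$, set
\[\langle a,b\rangle:=\int a^\vee b\qquad\text{and}\qquad(a,b):=\langle a,wb\rangle.\]
We call $(\ ,\ )$ the \emph{Hodge form}. The adjoint of a linear map $T$ with respect to Hodge forms is denoted by $T^\dagger$.
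\end{defn}

\begin{lemma}\label{lem:hodge}
The Hodge form is symmetric and nondegenerate, and \eqref{lefdec} is an orthogonal decomposition. For $x,x'\in P_s\subset V^p(X)$ we have
\[(x,x')=\frac{(-1)^p}{s!}\int L^sxx'\qquad\text{and}\qquad(L^tx,L^tx')=\frac{t!\,s!}{(s-t)!}\,(x,x').\]
If $n$ is even and $y\in P_0$, then $(a,y)=(-1)^{n/2}\int ay$ for all $a\in V(X)$.
\end{lemma}

\begin{proof}
Nondegeneracy is Poincar\'e duality. Let $x\in P_s$ and $x'\in P_{s'}$. By \eqref{weyl}, $(L^tx,L^{t'}x')$ vanishes unless the two classes have the same weight, and then it is a multiple of $\int L^{(s+s')/2}xx'$. This is zero if $s\ne s'$, since the exponent exceeds $\min(s,s')$. The displayed formulas follow from \eqref{weyl} and imply symmetry. The last claim holds because $wy=y$.
\end{proof}

We always give a product the sum of the polarizations of its factors. The K\"unneth decomposition
\begin{equation}\label{kunneth}
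V(X\times Y)=\bigl(V(X)\otimes V(Y)\bigr)\oplus\bigl(V^{\odd}(X)\otimes V^{\odd}(Y)\bigr)(-1)
\end{equation}
is $\SL_2$-equivariant, by the uniqueness of $\Lambda$. Its two summands are therefore orthogonal, and the Hodge form on the first is the tensor product of the Hodge forms of $X$ and $Y$.

\begin{example}\label{ex:lines}
For $(\P^1,\O(1))$, the basis $1,\pt$ is orthonormal. Hence the algebraic classes on $(\P^1)^m$ form a rational structure $R_m\subset V((\P^1)^m)$ on which the Hodge form is rational and positive definite. If $m=s+2p$, then $P_s\cap R_m$ has dimension $\binom mp-\binom m{p-1}$. For fixed $s$, this tends to infinity with $p$.
\end{example}

We will twice use the following consequence of the Hasse--Minkowski theorem \cite[Ch.~IV, \S3.2]{Ser73}: a positive definite quadratic form over $\Q$ of rank at least $4$ represents every positive rational number.

\section{Hard Lefschetz on projective bundles}\label{sec:bundles}

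In this section we prove the following result, which is the source of all the positivity in the paper.

\begin{prop}\label{prop:key}
Let $(W,L)$ be a polarized variety, let $j\ge1$, and let $\alpha\in P_j(W)$ be nonzero. Suppose that $z\in V^j(W)$ is algebraic and that
\[z\alpha=\mu L^j\alpha\]
for some $\mu\in\Qlb$. Then $\mu^2$ is not a negative rational number.
\end{prop}

The class $\alpha$ is not assumed to be algebraic. We begin with two lemmas. In what follows, $\int_{-1}^1du$ is the formal integral of a polynomial in $u$, which makes sense with coefficients in any $\Q$-vector space.

\begin{lemma}\label{lem:average}
Let $Z$ be a variety, and let $C,D\in\Pic(Z)_\Q$ be such that $C+D$ and $C-D$ are ample. Let $\zeta\in V(Z)$ be a nonzero class of weight $-N$, with $N\ge1$, which is killed by every monomial of degree $N+1$ in $C$ and $D$. Then
\[\int_{-1}^1(C+uD)^N\zeta\,du\ne0.\]
\end{lemma}

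\begin{proof}
After scaling, we may assume that $C_\pm:=C\pm D$ are ample line bundles. Their direct sum is ample, so $\eta:=c_1(\O(1))$ is a polarization on $B:=\P(C_+\oplus C_-)$. The pullback of $\zeta$ to $B$ is nonzero of weight $-N-1$. By hard Lefschetz, $\eta^{N+1}\zeta\ne0$.

Set $h_N:=\sum_{i=0}^NC_+^iC_-^{N-i}$. The relation $(\eta-C_+)(\eta-C_-)=0$ gives, by induction,
\[\eta^{N+1}=h_N\,\eta-C_+C_-h_{N-1}.\]
The last term kills $\zeta$ by hypothesis, so $h_N\zeta\ne0$. We conclude by the polynomial identity $h_N=\frac{N+1}2\int_{-1}^1(C+uD)^Ndu$.
\end{proof}

\begin{lemma}\label{lem:volume}
In the situation of Proposition~\ref{prop:key}, there are vector bundles $E_+$ and $E_-$ on $W$ of the same rank $r$, and a positive integer multiple $\nu$ of $\mu$, with the following properties. Set $J:=j+r-1$, and let $\xi$ denote $c_1(\O(1))$ on $W_\pm:=\P(E_\pm)$. Then the pullback of $\alpha$ to $W_\pm$ has weight $-J$, it is killed by every monomial of degree $J+1$ in $L$ and $\xi$, and
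\[(sL+\xi)^J\alpha=\Bigl(\tbinom Jj s^j\pm\nu\Bigr)\beta_\pm,\qquad\text{where }\beta_\pm:=L^j\xi^{r-1}\alpha.\]
\end{lemma}

\begin{proof}
The Chern character $K_0(W)_\Q\to\CH^*(W)_\Q$ is an isomorphism, so there are vector bundles $E_1,E_2$ and an integer $m>0$ with $\ch(E_1)-\ch(E_2)=mz$. For $a\gg0$ the bundle $E_2^\vee\otimes L^{\otimes a}$ is globally generated. Hence $E_2$ is a subbundle of $(L^{\otimes a})^{\oplus r}$ for some $r$; let $Q$ be the quotient. Then $E_+:=(E_1\oplus Q)\otimes L^{\otimes -a}$ has Chern character $r+mze^{-aL}$. We construct $E_-$ in the same way after exchanging $E_1$ and $E_2$. Adding trivial summands, we may assume that both have the same rank $r>j$.

Since $Lz\alpha=\mu L^{j+1}\alpha=0$, we have
\[\ch(E_\pm)\,\alpha=(r\pm m\mu L^j)\,\alpha.\]
As $L^{2j}\alpha=0$, any product of two or more classes $\ch_i(E_\pm)$ with $i\ge1$ kills $\alpha$. Set $\nu:=(j-1)!\,m\mu$. Newton's identities now give $c_j(E_\pm)\alpha=\pm(-1)^{j-1}\nu L^j\alpha$, and $c_i(E_\pm)\alpha=0$ for $i\ne0,j$. On $W_\pm$, the relation $\sum_i(-1)^ic_i(E_\pm)\xi^{r-i}=0$ yields
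\[\xi^r\alpha=\pm\nu L^j\xi^{r-j}\alpha,\qquad\text{and hence}\qquad L\xi^r\alpha=0.\]

Thus $L^a\xi^b\alpha=0$ if $a>j$, and also if $a\ge1$ and $b\ge r$. In degree $J$, this leaves only $L^j\xi^{r-1}\alpha=\beta_\pm$ and $\xi^J\alpha=\pm\nu\beta_\pm$. In degree $J+1$, it leaves only $\xi^{J+1}\alpha=\pm\nu L^j\xi^r\alpha$, which is zero. The weight of $\alpha$ is $-J$ because $\dim W_\pm=\dim W+r-1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Suppose that $\mu^2$ is a negative rational number. We embed $\Q(\mu)$ in $\C$, so that the number $\nu$ of Lemma~\ref{lem:volume} is nonzero and purely imaginary. Choose an integer $s_0\ge1$ such that $sL+\xi$ is ample on both $W_+$ and $W_-$ for all rational $s\ge s_0-1$. Set $c:=\binom Jj$ and
\[G(t):=\frac{\bigl(c(s_0+t)^j+\nu\bigr)\bigl(c(s_0-t)^j-\nu\bigr)}{c^2s_0^{2j}-\nu^2}\in\Q(\mu)[t].\]
The denominator is a positive rational number.

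\medskip\noindent\textit{Step 1: There is a $d_0>0$ such that}
\begin{equation}\label{nonvanish}
\int_{-1}^1G(\varepsilon u)^M(1-du^2)\,du\ne0
\end{equation}
\textit{for all integers $M\ge1$ and all rational numbers $0<\varepsilon\le1$ and $0<d<d_0$.}

Let $\Sigma$ be the blow-up of $\P^2$ at four points, with a polarization $H$. The space $H^\perp\subset\Pic(\Sigma)_\Q$ is negative definite of rank $4$. So for each rational $d>0$ there is a class $F\in H^\perp$ with $F^2=-dH^2$. Since $H^\perp$ is definite and the ample cone is open, there is a $d_0>0$ such that $H\pm F$ are ample whenever $d<d_0$.

Consider the variety and the class
\[Z:=W_+^M\times W_-^M\times\Sigma,\qquad\zeta:=\alpha^{\otimes2M}\otimes1.\]
The class $\zeta$ is nonzero of weight $-N$, where $N:=2MJ+2$. Let $C+uD$ be the sum of the pullbacks of $(s_0+\varepsilon u)L+\xi$ from each factor $W_+$, of $(s_0-\varepsilon u)L+\xi$ from each factor $W_-$, and of $H+uF$ from $\Sigma$. Then $C\pm D$ are ample.

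By Lemma~\ref{lem:volume}, a monomial in the pullbacks of $L,\xi,H,F$ kills $\zeta$ unless it has degree at most $J$ on each factor $W_\pm$ and degree at most $2$ on $\Sigma$. Hence all such monomials of degree $N+1$ kill $\zeta$, and in degree $N$ only those attaining all these bounds contribute. As $(H+uF)^2=(1-du^2)H^2$, we obtain
\[(C+uD)^N\zeta=c'\,G(\varepsilon u)^M(1-du^2)\;\beta_+^{\otimes M}\otimes\beta_-^{\otimes M}\otimes H^2,\]
with $c'\in\Q$ independent of $u$. Now \eqref{nonvanish} follows from Lemma~\ref{lem:average}.

\medskip\noindent\textit{Step 2: There are $M$, $\varepsilon$ and $d$ for which \eqref{nonvanish} fails.}

For real $t$ we have $G(-t)=\overline{G(t)}$. Therefore the two numbers
\[I_a(M,\varepsilon):=\int_{-1}^1u^a\,G(\varepsilon u)^M\,du\in\Q(\mu)\qquad(a=0,2)\]
are real, and hence rational. We also have $G(0)=1$ and
\[G'(0)=\frac{-2cjs_0^{j-1}\nu}{c^2s_0^{2j}-\nu^2}=\sqrt{-1}\,\theta\]
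for some real $\theta\ne0$.

The function $\int_{-1}^1\cos(\omega u)\,du=2\sin(\omega)/\omega$ changes sign at $\omega=\pi$, while $\int_{-1}^1u^2\cos(\pi u)\,du=-4/\pi^2$. We may therefore fix $\omega$ slightly larger than $\pi$ such that
\[0<\frac{\int_{-1}^1\cos(\omega u)\,du}{\int_{-1}^1u^2\cos(\omega u)\,du}<d_0.\]
Choose positive rational numbers $\varepsilon_M$ with $M\varepsilon_M|\theta|\to\omega$. Then $G(\varepsilon_Mu)^M$ converges uniformly on $[-1,1]$ to $\exp(\pm\sqrt{-1}\,\omega u)$, where the sign is that of $\theta$. Hence $I_a(M,\varepsilon_M)$ converges to $\int_{-1}^1u^a\cos(\omega u)\,du$. For large $M$ we thus have $\varepsilon_M\le1$, and
\[d:=I_0(M,\varepsilon_M)/I_2(M,\varepsilon_M)\]
is a rational number in $(0,d_0)$. With these choices, the integral in \eqref{nonvanish} equals $I_0-dI_2=0$. This contradicts Step~1.
\end{proof}

\section{Positivity for algebraic correspondences}\label{sec:pos}

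In this section we prove the following theorem.

\begin{thm}\label{thm:pos}
Let $X$ and $Y$ be polarized varieties over an algebraically closed field $k$, and let $\Gamma\colon V(X)\to V(Y)$ be induced by a class in $\CH^*(X\times Y)_\Q$. Then $\Gamma^\dagger\Gamma$ has no negative rational eigenvalue.
\end{thm}

In Section~\ref{sec:sym}, we restate Proposition~\ref{prop:key} for symmetric correspondences with a primitive eigenvector. Two things prevent us from applying this directly: $\Gamma^\dagger$ need not be algebraic, and an eigenvector of $\Gamma^\dagger\Gamma$ need not be primitive. We treat the first in Section~\ref{sec:cramer} and the second in Section~\ref{sec:finite}. In Section~\ref{sec:special}, we pass to arbitrary fields.

Until Section~\ref{sec:special}, we assume $k=\overline\F_p$. The projectors onto the groups $H^i$ are then induced by algebraic cycles with rational coefficients \cite[Thm.~2]{KM74}. We call a linear map $V(S)\to V(S')$ \emph{algebraic} if the element of $V(S)\otimes V(S')\subset V(S\times S')$ corresponding to it under Poincar\'e duality is an algebraic class. Because the projectors are algebraic, every map induced by a class in $\CH^*(S\times S')_\Q$ is algebraic in this sense.

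An operator on $V(S_1)\otimes\dots\otimes V(S_m)$ will be viewed as an operator on $V(S_1\times\dots\times S_m)$ that is zero on the other K\"unneth components. With this convention, permutations of tensor factors are algebraic. Algebraic maps are closed under $\Q$-linear combinations, composition, tensor products, and the transpose $T\mapsto T^t$ for the pairing $\int ab$. We call $T$ \emph{symmetric} if $T^t=T$.

\subsection{Symmetric correspondences}\label{sec:sym}
For $e\ge0$, we say that an endomorphism of $V(S)$ has \emph{type $e$} if it maps weight $-e$ to weight $e$ and vanishes in all other weights.

\begin{lemma}\label{lem:sym}
Let $(S,L)$ be a polarized variety of dimension $n\ge1$, and let $T$ be a symmetric algebraic endomorphism of $V(S)$ of type $e$. If $Tx=\mu L^ex$ for some nonzero $x\in P_e(S)$, then $\mu^2$ is not a negative rational number.
\end{lemma}

\begin{proof}
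Set $j:=n+e$. The class $z$ of $T$ is a symmetric tensor in $V^{j/2}(S)\otimes V^{j/2}(S)$. On $W:=S\times S$, with polarization $L_W$, consider the nonzero class
\[\alpha:=x\otimes1+1\otimes x.\]
It has weight $-j$, and it is killed by $L_W^{j+1}$ because $L^{e+1}x=0$ and $L^{n+1}=0$. Moreover,
\begin{align*}
L_W^j\alpha&=\tbinom je\bigl(\textstyle\int L^n\bigr)\,(L^ex\otimes\pt+\pt\otimes L^ex),\\
z\alpha&=\pt\otimes Tx+Tx\otimes\pt.
\end{align*}
So $z\alpha=\mu'L_W^j\alpha$, where $\mu'$ is a positive rational multiple of $\mu$, and Proposition~\ref{prop:key} applies.
\end{proof}

\subsection{Inverting the Lefschetz isomorphism}\label{sec:cramer}
We fix a polarized variety $(S,L)$ of dimension $n\ge1$ and write $V:=V(S)$. We show, by Cramer's rule, that the inverse of the Lefschetz isomorphism becomes algebraic after tensoring with a determinant.

\begin{cons}\label{cons:delta}
Write $V=V_-\oplus V_0\oplus V_+$ according to the sign of the weight, with projectors $\pi_-,\pi_0,\pi_+$. Let $\rho$ be the algebraic endomorphism of $V$ that equals $L^a$ in weight $-a$ for each $a>0$, and vanishes on $V_0\oplus V_+$. It restricts to an isomorphism $V_-\to V_+$. Let $\sigma$ be the inverse of this isomorphism, extended by zero on $V_-\oplus V_0$. Both $\rho$ and $\sigma$ are symmetric. Let $\cA$ be the $\Q$-algebra generated by $\sigma$ and the algebraic endomorphisms of $V$.

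Set $b:=\dim V_-\geq 1$. Let $\alt$ be the projector of $V^{\otimes b}$ onto the alternating tensors, and write $y_1\wedge\dots\wedge y_b:=\alt(y_1\otimes\dots\otimes y_b)$. We define
\[\delta:=\alt\circ\,\rho^{\otimes b}.\]
This is a symmetric algebraic endomorphism of $V^{\otimes b}\subset V(S^b)$, since $\alt$ and $\rho^{\otimes b}$ are symmetric and algebraic and commute with each other.
\end{cons}

\begin{lemma}\label{lem:cramer}
With notation as in Construction~\ref{cons:delta}, the following hold.
\begin{enumerate}[{\rm(a)}]
\item For $0\le t,t'\le s$, the algebra $\cA$ contains the operator that sends $L^tx$ to $L^{t'}x$ for $x\in P_s$ and kills the other summands of \eqref{lefdec}. Moreover, $\cA$ is stable under $T\mapsto T^\dagger$.
\item For each $T\in\cA$, the operator $T\otimes\delta^{\otimes N}$ is algebraic for all $N\gg0$.
\item There are $f>0$, a nonzero class $x_0\in P_f(S^b)\cap V^{\otimes b}$, and $c\in\Q^\times$ such that $\delta$ has type $f$ and $\delta x_0=cL^fx_0$.
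\end{enumerate}
\end{lemma}

\begin{proof}
(a) The operator $*:=\rho+\pi_0+\sigma$ sends $L^tx$ to $L^{s-t}x$ for $x\in P_s$. Hence $\Theta:={*}L{*}$ kills $x$ and sends $L^tx$ to $L^{t-1}x$ for $1\le t\le s$. The required operator is $L^{t'}\pi(1-L\Theta)\Theta^t$, where $\pi$ is the projector onto weight $-s$. By \eqref{weyl}, it follows that $w^{\pm1}\in\cA$. The algebra $\cA$ also contains the operator $\epsilon\colon a\mapsto a^\vee$, and it is stable under transposition because its set of generators is. Finally, $T^\dagger=w^{-1}(\epsilon T\epsilon)^tw$.

(b) Consider the set of $T$ such that $T\otimes\delta^{\otimes N}$ is algebraic for some $N$. Since $\delta$ is algebraic, $N$ may always be increased, so this set is a $\Q$-vector space. It is closed under composition because
\[T_1T_2\otimes\delta^{\otimes N_1}\otimes\delta^{\otimes N_2}=(T_1\otimes\delta^{\otimes N_1}\otimes\id)\circ(T_2\otimes\id\otimes\delta^{\otimes N_2}).\]
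It remains to see that it contains $\sigma$. For $y,y_1,\dots,y_b\in V$, we claim that
\begin{equation}\label{cramer}
\sigma y\otimes(\rho y_1\wedge\dots\wedge\rho y_b)=\sum_{i=1}^b\pi_-y_i\otimes(\rho y_1\wedge\dots\wedge\pi_+y\wedge\dots\wedge\rho y_b),
\end{equation}
where $\pi_+y$ replaces $\rho y_i$ in the $i$-th term. On both sides the first tensor factor lies in $V_-$, so we may check this after applying $\rho$ to that factor. With $u:=\pi_+y$ and $u_i:=\rho y_i$, it becomes
\[u\otimes(u_1\wedge\dots\wedge u_b)=\sum_iu_i\otimes(u_1\wedge\dots\wedge u\wedge\dots\wedge u_b),\]
which is Cramer's rule in the $b$-dimensional space $V_+$. The right side of \eqref{cramer} is built from $\pi_\pm$, $\rho$ and permutations. Thus $\sigma\otimes\delta$ is algebraic.

(c) Choose a basis $x_1,\dots,x_b$ of $V_-$ adapted to \eqref{lefdec}. Set $x_0:=x_1\wedge\dots\wedge x_b$, and let $-f$ be its weight. The operator $\delta$ factors through the projector $\alt\circ\,\pi_-^{\otimes b}$, which preserves weights and has image $\Qlb x_0$. Since $\delta x_0=\rho x_1\wedge\dots\wedge\rho x_b$ has weight $f$, we see that $\delta$ has type $f$.

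The operator $\Lambda$ preserves $V_-$ and is nilpotent, so it acts by zero on $\bigwedge^bV_-$. Hence $x_0\in P_f(S^b)$. Applying \eqref{weyl} on $S^b$ gives
\[L^fx_0/f!=wx_0=wx_1\wedge\dots\wedge wx_b.\]
By \eqref{weyl} on $S$, each $wx_i$ is a nonzero rational multiple of $\rho x_i$, which proves the claim.
\end{proof}

\subsection{Results over $\overline\F_p$}\label{sec:finite}
We keep the notation of Section~\ref{sec:cramer}. The next lemma moves all of $V$ into the middle primitive cohomology of a larger variety.

\begin{lemma}\label{lem:embed}
For large $m\equiv n\pmod2$, there are linear maps
\[\iota_1,\iota_2\colon V\to P_0\bigl(S\times(\P^1)^m\bigr)\]
that preserve the Hodge forms, have orthogonal images, and are finite sums of maps $v\mapsto Tv\otimes r$ with $T\in\cA$ and $r\in R_m$.
\end{lemma}

\begin{proof}
For $x\in P_s(S)$ and $r\in P_s((\P^1)^m)$, the class
\[[x,r]:=\sum_{t=0}^s(-1)^tL^tx\otimes L^{s-t}r\]
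has weight $0$ and is killed by the polarization, so it lies in $P_0$. By Lemma~\ref{lem:hodge}, such classes are orthogonal for different values of $s$, and for equal values
\[([x,r],[x',r'])=(s+1)(s!)^2\,(x,x')(r,r').\]

Let $s\le n$ with $s\equiv n\pmod2$. By Example~\ref{ex:lines}, the space $P_s\cap R_m$ is positive definite, and its dimension is as large as we wish. Applying the Hasse--Minkowski theorem to successive orthogonal complements, we find pairwise orthogonal vectors $r_{a,s,t}\in P_s\cap R_m$, for $a\in\{1,2\}$ and $0\le t\le s$, with
\[(r_{a,s,t},r_{a,s,t})=\frac{t!}{(s-t)!\,(s+1)!}.\]
Define $\iota_a(L^tx):=[x,r_{a,s,t}]$ for $x\in P_s(S)$. The statements on Hodge forms follow from Lemma~\ref{lem:hodge}, and the last statement from Lemma~\ref{lem:cramer}(a).
\end{proof}

\begin{prop}\label{prop:endo}
For $T\in\cA$, the operator $T^\dagger T$ has no negative rational eigenvalue.
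\end{prop}

\begin{proof}
Suppose that $T^\dagger Tv=\lambda v$, with $v\ne0$ and $\lambda$ a negative rational number. Let $S':=S\times(\P^1)^m$ and $\iota_1,\iota_2$ be as in Lemma~\ref{lem:embed}, so that $\iota_a^\dagger\iota_a=\id$ and $\iota_1^\dagger\iota_2=\iota_2^\dagger\iota_1=0$. Define an endomorphism of $V(S')$ by
\[T':=\iota_2T\iota_1^\dagger+\iota_1T^\dagger\iota_2^\dagger.\]
It is self-adjoint for the Hodge form, and its image lies in $P_0(S')$. Hence it kills the other summands of the Lefschetz decomposition, so it has type $0$. By the last statement of Lemma~\ref{lem:hodge}, it is also symmetric. Since $T'^2\iota_1v=\lambda\iota_1v$, the operator $T'$ has an eigenvector $y$ whose eigenvalue $\mu$ satisfies $\mu^2=\lambda$. As $\mu\ne0$, we have $y\in P_0(S')$.

By Lemma~\ref{lem:cramer}(a), $T'$ is a finite sum of operators $T_i\otimes\varphi_i$, where $T_i\in\cA$ and $\varphi_i$ is a $\Q$-linear endomorphism of $R_m$. Each $\varphi_i$ is algebraic. By Lemma~\ref{lem:cramer}(b), there is therefore an $N$ such that
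\[T'':=T'\otimes\delta^{\otimes N}\]
is an algebraic endomorphism of $V(S'\times S^{bN})$. It is symmetric of type $Nf$. The class $x:=y\otimes x_0^{\otimes N}$ lies in $P_{Nf}$, and since $Ly=0$ and $L^{f+1}x_0=0$, Lemma~\ref{lem:cramer}(c) gives
\[T''x=\mu c^N\,y\otimes(L^fx_0)^{\otimes N}=\mu c^N\frac{(f!)^N}{(Nf)!}\,L^{Nf}x.\]
The square of the last coefficient is a negative rational number. This contradicts Lemma~\ref{lem:sym}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pos} when $k=\overline\F_p$]
If $X$ and $Y$ are both points, then $\Gamma^\dagger\Gamma$ is the square of a rational number. Otherwise, set $S:=X\times Y$. The map $\varphi\colon V(Y)\to V(X)$ given by $\varphi(a):=(a,1_Y)\,1_X$ is algebraic. It satisfies $\varphi^\dagger\varphi(1_Y)=c\,1_Y$, where $c=(1_X,1_X)(1_Y,1_Y)$ is a positive rational number. Let $T$ be $\Gamma\otimes\varphi$ followed by the exchange of the two factors. This is an algebraic endomorphism of $V(S)$ with
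\[T^\dagger T=\Gamma^\dagger\Gamma\otimes\varphi^\dagger\varphi.\]
If $\lambda$ is an eigenvalue of $\Gamma^\dagger\Gamma$, then $c\lambda$ is an eigenvalue of $T^\dagger T$, and Proposition~\ref{prop:endo} applies.
\end{proof}

\subsection{Results over arbitrary fields via specialization}\label{sec:special}

\begin{proof}[Proof of Theorem~\ref{thm:pos} in general]
Write the class inducing $\Gamma$ as a rational combination of Chern characters of vector bundles on $X\times Y$. There is a finitely generated $\Z[1/\ell]$-algebra $R\subset k$ over which $X$ and $Y$ have smooth, projective models with geometrically connected fibers, such that these bundles extend and the polarizations extend to relatively ample line bundles.

A closed point of $\operatorname{Spec}R$ has a finite residue field, of characteristic $p\ne\ell$. Let $X_0$ and $Y_0$ be the geometric fibers over it. Smooth and proper base change identifies the cohomology rings of $X$, $Y$ and $X\times Y$ with those of $X_0$, $Y_0$ and $X_0\times Y_0$, compatibly with pullbacks, trace maps and Chern classes. So it identifies $\Gamma^\dagger\Gamma$ with an operator of the same kind over $\overline\F_p$.
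\end{proof}

\begin{rmk}
Take $X$ to be a point and $\Gamma(1)$ to be an algebraic class $z\in P_s(Y)\subset V^p(Y)$. Then $\Gamma^\dagger\Gamma$ is the rational number $(z,z)$, and the theorem reduces to the Hodge--Riemann inequality $(-1)^p\int L^sz^2\ge0$. The standard conjecture of Hodge type asks for strict inequality whenever $z\ne0$. We neither prove nor use this.
\end{rmk}

\section{Consequences for derived equivalences}\label{sec:derived}

In this section $k$ is arbitrary, and $X$ and $Y$ are derived equivalent varieties over $k$. They have the same dimension $n$ \cite[Prop.~4.1]{Huy06}. The equivalence is a Fourier--Mukai transform whose kernel $\cE\in D(X\times Y)$ is unique up to isomorphism \cite[Thm.~3.2.1]{Orl03}. We write $\Phi$ for the map on cohomology induced by the Mukai vector
\[\gamma:=\ch(\cE)\sqrt{\td(X\times Y)}.\]
It gives the isomorphisms \eqref{mukai}, and its inverse is induced by the kernel of the inverse equivalence \cite[\S5.2]{Huy06}. We choose polarizations on $X$ and $Y$ defined over $k$, so that the actions of $\SL_2(\Qlb)$ commute with the Galois action.

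We use two standard facts about finite-dimensional representations of a group over $\Ql$. Two such representations that become isomorphic over $\Qlb$ are isomorphic (Noether--Deuring). Also, the Krull--Schmidt theorem holds, so direct summands may be cancelled, and $U^{\oplus2}\cong U'^{\oplus2}$ implies $U\cong U'$.

\subsection{Results in arbitrary dimension}

\begin{thm}\label{thm:modfour}
For $e\in\{0,1\}$, there is a Galois equivariant isomorphism
\[\bigoplus_{j\equiv e\ (2)}H^{n+2j}(X)(j)\cong\bigoplus_{j\equiv e\ (2)}H^{n+2j}(Y)(j).\]
\end{thm}

We begin with a variant of the fact that $\Phi$ preserves the Mukai pairing \cite[Prop.~5.44]{Huy06}.

\begin{lemma}\label{lem:isometry}
For $a\in V(X)$ and $b\in V(Y)$, we have $\langle\Phi a,b\rangle=\langle a,\Phi^{-1}b\rangle$.
\end{lemma}

\begin{proof}
We omit pullbacks to $X\times Y$ from the notation. The left and right adjoints of the equivalence have kernels $\cE^\vee\otimes\omega_Y[n]$ and $\cE^\vee\otimes\omega_X[n]$ \cite[Prop.~5.9]{Huy06}. Both adjoints are inverse to the equivalence, so these kernels are isomorphic. Set $\kappa:=K_Y-K_X$. Since $\td(X\times Y)^\vee=\td(X\times Y)\,e^{K_X+K_Y}$, their Mukai vectors are
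\[(-1)^n\gamma^\vee e^{\kappa/2}\qquad\text{and}\qquad(-1)^n\gamma^\vee e^{-\kappa/2}.\]
The class $e^{\kappa/2}-e^{-\kappa/2}$ is $\kappa$ times a unit, so $\kappa\gamma^\vee=0$. Thus $\Phi^{-1}$ is induced by $(-1)^n\gamma^\vee$. Pushforward to $Y$ lowers codimension by $n$, and therefore
\[\langle\Phi a,b\rangle=(-1)^n\int_{X\times Y}a^\vee\gamma^\vee b=\langle a,\Phi^{-1}b\rangle.\qedhere\]
\end{proof}

Over $\C$, one would now compare signatures. Instead, we correct $\Phi$ so that it commutes with $w$.

\begin{prop}\label{prop:psi}
The map
\[\Psi:=\Phi w_X+w_Y\Phi\colon V(X)\to V(Y)\]
is a Galois equivariant isomorphism, and $\Psi w_X=w_Y\Psi$. If $n$ is odd, the same holds with $V^{\odd}$ in place of $V$.
\end{prop}

\begin{proof}
Equivariance is clear. The identity $\Psi w_X=w_Y\Psi$ holds because $w_X^2$ and $w_Y^2$ are the same scalar. By Lemma~\ref{lem:isometry},
\[(\Phi a,b)=\langle\Phi a,w_Yb\rangle=\langle a,\Phi^{-1}w_Yb\rangle,\]
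so $\Phi^\dagger=w_X^{-1}\Phi^{-1}w_Y$. Hence
\[\Psi=\Phi w_X\,(1+\Phi^\dagger\Phi),\]
which is invertible by Theorem~\ref{thm:pos}.

Now let $n$ be odd, and choose an elliptic curve $E$ over $k$. The kernel $\cE\boxtimes\O_\Delta$ gives an equivalence $D(X\times E)\cong D(Y\times E)$ that acts on cohomology by $\Phi\otimes\id$. We apply the first statement to it. The resulting isomorphism respects the decomposition \eqref{kunneth}. Since $V^{\odd}(E)$ has weight $0$, the group $\SL_2$ acts trivially on it, so on the second summand this isomorphism is $(\Phi w_X+w_Y\Phi)\otimes\id$. As $V^{\odd}(E)\ne0$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:modfour}]
Let $U(X)$ be $V(X)$ if $n$ is even and $V^{\odd}(X)$ if $n$ is odd. Up to a Tate twist depending only on $n$,
\[U(X)=\bigoplus_jH^{n+2j}(X)(j)\otimes\Qlb.\]
In $\SL_2(\Qlb)$, the element $w$ is conjugate to $\operatorname{diag}(\sqrt{-1},-\sqrt{-1})$, which acts on the $j$-th summand by $(-1)^j$. A conjugating element commutes with the Galois action. So, as a Galois representation, the $(-1)^e$-eigenspace of $w_X$ is isomorphic to the sum of the terms with $j\equiv e\pmod2$. The same is true for $Y$. By Proposition~\ref{prop:psi}, $\Psi$ identifies the eigenspaces of $w_X$ with those of $w_Y$. This gives the required isomorphism over $\Qlb$, and hence over $\Ql$.
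\end{proof}

\subsection{Fourfolds and their zeta functions}
We will use the Galois equivariant isomorphisms
\begin{equation}\label{known}
H^{n-a}(X)\cong H^{n+a}(X)(a)\qquad\text{and}\qquad H^1(X)\cong H^1(Y).
\end{equation}
The first is hard Lefschetz. The second holds for derived equivalent varieties over any field by \cite[Cor.~A.4]{Hon18}.

\begin{thm}\label{thm:four}
If $n=4$, then $H^i(X)\cong H^i(Y)$ as Galois representations for all $i$. If moreover $k=\F_q$, then $\#X(\F_{q^m})=\#Y(\F_{q^m})$ for all $m\ge1$.
\end{thm}

\begin{proof}
By hard Lefschetz, it suffices to treat $i\le4$. The case $i=0$ is trivial, and $i=1$ is \eqref{known}. The second representation in \eqref{mukai} is $H^1(1)^{\oplus2}\oplus H^3(2)^{\oplus2}$, which gives $i=3$, as in \cite{ACMV}.

The two representations in Theorem~\ref{thm:modfour} are
\[H^4\oplus\Ql(-2)^{\oplus2}\qquad\text{and}\qquad H^2(-1)^{\oplus2},\]
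which give $i=4$ and $i=2$. The last statement follows from the Grothendieck--Lefschetz trace formula.
\end{proof}

\begin{cor}\label{cor:higher}
If $n\le7$, then $H^{n-2}(X)\cong H^{n-2}(Y)$ as Galois representations. If $n=5$, then $H^i(X)\cong H^i(Y)$ for all odd $i$.
\end{cor}

\begin{proof}
For $n\le7$, the representation with $e=1$ in Theorem~\ref{thm:modfour} is
\[H^{n-2}(-1)^{\oplus2}\oplus H^{n-6}(-3)^{\oplus2},\]
and $H^{n-6}$ is a derived invariant because $n-6\le1$. For $n=5$, the one with $e=0$ is $H^5\oplus H^1(-2)^{\oplus2}$. We conclude by \eqref{known}.
\end{proof}

\begin{rmk}
For fivefolds, \eqref{mukai} also shows that $H^2(1)\oplus H^4(2)$ is a derived invariant. By Corollary~\ref{cor:higher}, the analogue of Theorem~\ref{thm:four} in dimension five is thus reduced to the derived invariance of $H^2$.
\end{rmk}

\subsection{Fourfolds of Kummer type}
Let $A$ be an abelian surface over $k$, and let $v$ be a Mukai vector with $v^2=6$ as in \cite[Setting~2.4]{FH}. Let $K_A(v)$ be the Albanese fiber of the corresponding moduli space of sheaves. Let $G_A(v)\leqslant(A_\kbar\times\hat A_\kbar)[3]$ be the group of translations and twists by line bundles that preserve it.

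\begin{cor}\label{cor:kummer}
Suppose that two such fourfolds $K_A(v)$ and $K_B(v')$ are derived equivalent over $k$. Then there are isomorphisms of Galois representations
\[H^2(A)\cong H^2(B)\qquad\text{and}\qquad\Ql[G_A(v)]\cong\Ql[G_B(v')].\]
\end{cor}

\begin{proof}
By \cite[Lem.~5.7 and Thm.~1.1]{FH}, we have
\begin{align*}
H^2(K_A(v))(1)&\cong H^2(A)(1)\oplus\Ql,\\
H^4(K_A(v))(2)\oplus\Ql&\cong\Sym^2\bigl(H^2(K_A(v))(1)\bigr)\oplus\Ql[G_A(v)],
\end{align*}
and likewise for $K_B(v')$. We apply Theorem~\ref{thm:four} in degrees $2$ and $4$ and cancel.
\end{proof}

\end{document}
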